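\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newenvironment{pf}{\medskip\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\im}{\mathrm i}
\newcommand{\del}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\RCD}{\mathrm{RCD}}

\begin{document}

\title{Ricci Curvature of Limits of Conformal Field Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Preface}

This work concerns the boundary of the moduli space of two-dimensional
conformal field theories. We prove that a limit of unitary theories is a space
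of non-negative Ricci curvature whose dimension is at most the central charge,
as Kontsevich and Soibelman conjectured. The notion of limit is part of the
statement and is given in section \ref{S:limits}. Only four-point functions
enter. We assume neither rationality nor modular invariance nor a Lagrangian.
References and credits are collected in Appendix \ref{A:notes}.

\head{Terminology}
A statement carries the number of the section in which it appears.

\head{Notation}
Inner products are antilinear in the first argument. We write $\im$ for the
imaginary unit and $z_{ij}$ for $z_i-z_j$.

\section{Introduction}

\head{Summary}
Section \ref{S:overview} describes the problem. Section \ref{S:cft} lists the
axioms. The three results are stated in sections
\ref{S:limits}--\ref{S:towers}. Examples and open questions follow in sections
\ref{S:examples} and \ref{S:open}.

\subsection{Overview}\label{S:overview}

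Rosellen's thesis on OPE-algebras grew out of a study of moduli spaces of
conformal field theories, and its guiding examples are the toroidal theories of
Kapustin and Orlov. In these examples the algebra remembers the geometry. When
the torus becomes large, certain fields become light. Their operator product
turns into the product of functions on the torus, and their scaling dimensions
turn into the eigenvalues of its Laplacian.

Kontsevich and Soibelman proposed in 2000 that every degeneration has this
form. For a sequence of unitary theories with central charge at most $c$ and
with gap tending to zero, they expected that
\begin{enumerate}
\item[$(a)$] the light fields form the algebra of functions on a space $X$;
\item[$(b)$] the rescaled Hamiltonian is a second-order operator and so gives
$X$ a metric;
\item[$(c)$] the dimension of $X$ is at most $c$;
\item[$(d)$] the Ricci curvature of $X$ is non-negative.
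\end{enumerate}
Roggenkamp and Wendland made the notion of limit precise, obtained commutative
algebras as in $(a)$, and computed examples. Kontsevich gave a physical
argument for $(d)$. Ooguri and Wang found the currents that underlie $(c)$. To
our knowledge, no metric space with properties $(b)$--$(d)$ has been
constructed for a general class of theories.

Our first result proves $(a)$--$(d)$ for every convergent sequence, without any
smoothness assumption on the limit. The second is an analogue of Gromov's
precompactness theorem: at the scale of its radius, every degenerating sequence
has a convergent subsequence. The third has no convergence hypothesis and says
that one light field always comes with a tower of light fields.

The proofs rest on one identity for four points at the corners of a rectangle.
It forces the normalized derivatives of light fields to become holomorphic, so
that they obey Wick's formula in the limit. This gives $(b)$, and comparison
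with the stress tensor gives $(c)$. Reflection positivity at exponentially
short distances gives $(d)$. Finally we show that $(c)$ and $(d)$ together make
the intrinsic distance finite and separable.

\subsection{Conformal Field Theories}\label{S:cft}

We need only the bootstrap axioms for fields of dimension less than one.

\head{Definition}
A {\bf conformal field theory} of central charge $c$ consists of the following
data.

\begin{enumerate}
\item[$(i)$] A Hilbert space $\cH$ with commuting unitary representations
$(L_m)$ and $(\bar L_m)$ of the Virasoro algebra, the first of central charge
$c$. There is an orthonormal basis of joint eigenvectors of $L_0$ and
$\bar L_0$. The weights $h,\bar h$ are non-negative and the spins $h-\bar h$
are integers. The operator $D:=L_0+\bar L_0$ has compact resolvent, and its
kernel is spanned by a unit vector $1$.

States of dimension $h+\bar h<1$ are called {\bf light}. They have spin zero
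and are annihilated by $L_m$ and $\bar L_m$ for $m>0$.

\item[$(ii)$] An orthonormal basis $e_0=1,e_1,\dots$ of the light states with
dimensions $\Delta_0<\Delta_1\le\dots$, and real numbers $C_{ijk}$, symmetric
in all indices, with $C_{0jk}=\delta_{jk}$. We put $h_i:=\Delta_i/2$ and call
$\Delta_1$ the {\bf gap}.

\item[$(iii)$] Real analytic $\cH$-valued functions
$\Phi_{ij}(z,w)=\Phi_{ji}(w,z)$ of two distinct points of the open unit disc.
For $m\ge-1$ they satisfy
\begin{equation}\label{E:ward}
L_m\Phi_{ij}=\big(z^{m+1}\del_z+w^{m+1}\del_w
+(m+1)(h_iz^m+h_jw^m)\big)\Phi_{ij}
\end{equation}
and the same identities with bars. Moreover,
\begin{equation}\label{E:three}
\ip{e_k,\Phi_{ij}(z,w)}=C_{ijk}\,|z-w|^{2(h_k-h_i-h_j)}.
\end{equation}

\item[$(iv)$] Real analytic functions $\ip{e_i(z_1)e_j(z_2)e_k(z_3)e_l(z_4)}$
of four distinct points of the plane. They are symmetric under permutations of
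the four insertions, they are M\"obius covariant with factors
$|g'(z_1)|^{\Delta_i},\dots,|g'(z_4)|^{\Delta_l}$, and
\begin{equation}\label{E:four}
\ip{\Phi_{kl}(z_3,z_4),\Phi_{ij}(z_1,z_2)}
=\frac{\ip{e_i(z_1)e_j(z_2)e_k(1/\bar z_3)e_l(1/\bar z_4)}}
{|z_3|^{2\Delta_k}|z_4|^{2\Delta_l}}.
\end{equation}
\end{enumerate}

The case $m=0$ of \eqref{E:ward} gives, for $0<|t|\le1$,
\begin{equation}\label{E:scale}
\Phi_{ij}(tz,tw)=t^{L_0-h_i-h_j}\,\bar t^{\,\bar L_0-h_i-h_j}\,\Phi_{ij}(z,w).
\end{equation}
In particular, $\Phi_{ij}$ and its derivatives lie in the domain of every power
of $D$.

\head{Remark}
A simple unitary full vertex operator algebra provides these data. One takes a
real basis $(e_i)$ and puts
$\Phi_{ij}:=e^{wL_{-1}+\bar w\bar L_{-1}}Y(e_i,z-w)e_j$. Near the origin,
\eqref{E:four} follows from the axioms. Convergence in the whole disc follows
from Landau's theorem, because $\|\Phi_{ij}(tz,tw)\|^2$ is a series in real
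powers of $t$ with non-negative coefficients that continues analytically to
$0<t\le1$.

\subsection{Limits}\label{S:limits}

We define convergence and state the main theorem.

\head{Definition}
Let $\ep_n>0$ tend to zero. A sequence of conformal field theories
{\bf converges at scale} $\ep_n$ if the following holds.
\begin{enumerate}
\item[$(i)$] The limits $\la_i:=\lim\Delta_i/\ep_n\in[0,\infty]$ exist and
$\la_1>0$. Here $\Delta_i:=\infty$ if the $n$-th theory has no basis vector
$e_i$. Put $I:=\{i\mid\la_i<\infty\}$.
\item[$(ii)$] For $i,j,k\in I$ the numbers $C_{ijk}$ converge. We denote their
limits by the same symbol.
\item[$(iii)$] The limit matrices $M_i:=(C_{ijk})_{j,k\in I}$ are bounded on
$\ell^2(I)$, and $\sum_{i\in I}e^{-T\la_i}\|M_i\|^2<\infty$ for some $T>0$.
\end{enumerate}

Condition $(iii)$ will mean that the heat kernel of the limit is bounded at
some time. It holds for the eigenfunctions of every closed Riemannian manifold,
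and it plays the role of the diameter bound in Gromov's theorem. Since
$\|M_i\|\ge1$, it implies that only finitely many $\la_i$ lie below any bound.

The synthetic form of non-negative Ricci curvature for a metric measure space
is the condition $\RCD(0,\infty)$: the entropy is convex along Wasserstein
geodesics and the Cheeger energy is quadratic. For a complete Riemannian
manifold with measure $e^{-V}\mathrm{vol}$ it is equivalent to
$\mathrm{Ric}+\nabla^2V\ge0$.

\head{Theorem}{\it
Consider a convergent sequence of conformal field theories with central charges
at most $c$. There exist a complete separable metric space $X$, a probability
measure $m$ of full support on $X$, and an orthonormal basis $(e_i)_{i\in I}$
of $L^2(X,m)$ consisting of bounded Lipschitz functions, with the following
properties.
\begin{enumerate}
\item[$(i)$] We have $C_{ijk}=\int e_ie_je_k\,dm$, and $e_i$ is an
eigenfunction of the Laplacian of $X$ with eigenvalue $-\la_i$.
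\item[$(ii)$] The space $X$ satisfies $\RCD(0,\infty)$.
\item[$(iii)$] The dimension of $X$ is at most $c$, in the sense that for any
Sobolev functions $f_1,\dots,f_r$ the matrix $(\nabla f_i\cdot\nabla f_j)$ has
rank at most $c$ almost everywhere.
\end{enumerate}}

The proof is completed in section \ref{S:rcd}.

\subsection{Precompactness}\label{S:precompact}

Every degenerating sequence has a scale at which a subsequence converges.

\head{Definition}
For a single theory, let $M_i$ be the finite matrix $(C_{ijk})_{j,k}$. The
{\bf radius} of the theory is the least $R\ge0$ such that
$\sum_{i\ge1}e^{-R^2\Delta_i}M_i^2\le\frac12$.

\head{Corollary}{\it
Any sequence of conformal field theories with central charges at most $c$ and
gaps tending to zero has a subsequence that converges at scale $R_n^{-2}$. Its
limit is an $\RCD(0,\infty)$ space of dimension at most $c$. The limit is a
point if and only if $R_n^2\Delta_1\to\infty$ along the subsequence.}

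\begin{pf}
The $(0,0)$ entry of $M_i^2$ is $1$. Hence
$\sum_{i\ge1}e^{-R^2\Delta_i}\le\frac12$, so $R^2\Delta_1\ge\log2$ and
$R_n\to\infty$. Also $\|M_i\|^2\le e^{R^2\Delta_i}$. A diagonal argument gives
a subsequence satisfying $(i)$ and $(ii)$ of Definition \ref{S:limits}. The two
bounds pass to the limit and give $(iii)$ with $T=2$. Now apply Theorem
\ref{S:limits}. The limit is a point exactly when $I=\{0\}$.
\end{pf}

\subsection{Towers of Light Fields}\label{S:towers}

The next result needs no bound on the central charge or on the numbers
$C_{ijk}$.

\head{Theorem}{\it
There is a universal constant $\delta>0$ with the following property. If a
conformal field theory has a state of dimension $\Delta$ with
$0<\Delta<\delta$, then it has a state of dimension between $\frac54\Delta$ and
$5\Delta$.}

\medskip
The proof is given in section \ref{S:towerproof}.

\subsection{Examples}\label{S:examples}

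Known limits show that Theorem \ref{S:limits} cannot be strengthened in the
obvious ways.

The toroidal theories of a growing flat torus converge to that torus. Here the
dimension equals $c$.

The diagonal minimal models have $c<1$. They converge to a multiple of the
interval $[0,\pi]$ with measure $\frac2\pi\sin^2x\,dx$. Thus $m$ need not be
the Riemannian volume. Balls of radius $r$ around an endpoint have measure of
order $r^3$, so by the Bishop--Gromov inequality this space is not $\RCD(0,N)$
for any $N<3$. Hence $\infty$ cannot be replaced by $c$ in $(ii)$.

The $SU(2)$ WZW models have $c<3$ and converge to a round three-sphere. Thus
equality in $(iii)$ does not force the Ricci curvature to vanish.

\subsection{Open Questions}\label{S:open}

Parts of the picture of Kontsevich and Soibelman are not proved here.

We do not show that $R^2\Delta_1$ is bounded in terms of $c$. For a sequence
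along which it tends to infinity, Corollary \ref{S:precompact} yields only a
point. We do not show that the metric space $X$ is compact, although the
spectrum of the limit algebra is. We do not construct the expected bundle of
residual theories over $X$. Finally, the compactness conjecture for theories
whose gap is bounded below is not addressed.

\section{Four-Point Functions of Light Fields}\label{C:four}

\head{Summary}
In sections \ref{S:rect} and \ref{S:twist} we bound the antiholomorphic weight
of an operator product. In sections \ref{S:hol}--\ref{S:wick} we compute the
limits of four-point functions. In section \ref{S:towerproof} we prove Theorem
\ref{S:towers}.

\head{Conventions}
We consider an arbitrary sequence of theories and numbers $\ep=\ep_n\to0$, and
we omit the index $n$. In each theory we choose a fixed finite number of basis
vectors $e_i$ with $\Delta_i=O(\ep)$. Limits are taken along a free
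ultrafilter, and $\la_i:=\lim\Delta_i/\ep$. Bounded sequences of states have
limits in the ultraproduct of the Hilbert spaces. Constants in $O(\cdot)$ do
not depend on $n$ but may depend on the positions of the points.

A {\bf field} $a$ is one of the chosen $e_i$, of spin $s_a=0$, or
\[
J_i:=\ep^{-1/2}\,\del e_i,
\]
of spin $s_a=1$. In both cases $\bar h_a:=h_i$ and $h_a:=h_i+s_a$. Four-point
functions of fields and the states $\Phi_{ab}$ are defined by differentiation.
Under a M\"obius transformation $g$, the field $J_i(z)$ becomes
\begin{equation}\label{E:mix}
|g'(z)|^{\Delta_i}\big(g'(z)J_i(gz)+O(\ep^{1/2})\,e_i(gz)\big).
\end{equation}
The error term vanishes if $g$ is affine.

\subsection{The Rectangle Identity}\label{S:rect}

We apply reflection positivity in both axes of a rectangle.

Let $\kappa(z):=(z-\im)/(z+\im)$. For distinct points of the upper half-plane
put
\[
\Psi_{ij}(z,w):=|\kappa'(z)|^{\Delta_i}|\kappa'(w)|^{\Delta_j}\,
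\Phi_{ij}(\kappa z,\kappa w),
\]
and define $\Psi_{ab}$ by differentiation. From \eqref{E:four} and covariance
we get
\begin{equation}\label{E:half}
\ip{\Psi_{a_3a_4}(z_3,z_4),\Psi_{a_1a_2}(z_1,z_2)}
=\ip{a_1(z_1)a_2(z_2)a_3(\bar z_3)a_4(\bar z_4)}.
\end{equation}
The operators $P:=L_0-\frac12(L_1+L_{-1})$ and
$\bar P:=\bar L_0-\frac12(\bar L_1+\bar L_{-1})$ are non-negative, as in any
unitary lowest weight representation of $\mathfrak{sl}_2$. By \eqref{E:ward},
\begin{equation}\label{E:P}
P\Psi_{ab}=-\im(\del_z+\del_w)\Psi_{ab},\qquad
\bar P\Psi_{ab}=\im(\del_{\bar z}+\del_{\bar w})\Psi_{ab}.
\end{equation}
For $x,y>0$ we write $\Psi_{ab}[x,y]:=\Psi_{ab}(x+\im y,-x+\im y)$.

\head{Lemma}{\it
Put $\Psi:=\Psi_{ab}[x,y]$, $\Psi_a:=\Psi_{aa}[y,x]$, $\Psi_b:=\Psi_{bb}[y,x]$
and $\eta:=(-1)^{s_a+s_b}$. Then $\|\Psi\|^2=\eta\ip{\Psi_b,\Psi_a}$ and
\begin{equation}\label{E:rect}
y\,\ip{\Psi,\bar P\Psi}+\eta\,x\,\ip{\Psi_b,\bar P\Psi_a}
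=(\bar h_a+\bar h_b)\|\Psi\|^2.
\end{equation}
The same identity holds without bars.}

\begin{pf}
Let $G$ be the four-point function of $a,b,a,b$, evaluated at $z_1=x+\im y$,
$z_2=-x+\im y$, $z_3=\bar z_1$, $z_4=\bar z_2$. By \eqref{E:half},
$G=\|\Psi\|^2$. Multiplication by $\im$ moves $z_1,z_3$ to $\mp y+\im x$ and
$z_2,z_4$ to the conjugate points, and it contributes the factor $\eta$. Hence
$G=\eta\ip{\Psi_b,\Psi_a}$.

Write $\bar\del_k$ for the antiholomorphic derivative in the $k$-th point.
Translation and dilatation covariance give $\sum\bar\del_kG=0$ and
\[
-2(\bar h_a+\bar h_b)G=\sum\bar z_k\bar\del_kG
=2x(\bar\del_1+\bar\del_3)G-2\im y(\bar\del_1+\bar\del_2)G.
\]
By \eqref{E:P} the last term is $-2y\ip{\Psi,\bar P\Psi}$. In the rotated
picture the term before it is $-2\eta x\ip{\Psi_b,\bar P\Psi_a}$. This is
\eqref{E:rect}. The holomorphic computation is the same.
\end{pf}

\subsection{The Antiholomorphic Weight}\label{S:twist}

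We show that a product of two fields has antiholomorphic weight $O(\ep)$ on
average.

Put $M:=\max_a\|\Psi_{aa}[1,1]\|$. This number is positive by \eqref{E:three}.
For complex $\rho$ with $0<|\rho|<1$ we write
$\Phi_{ab}(\rho):=\Phi_{ab}(\rho,-\rho)$.

\head{Proposition}{\it
Let $\Phi:=\Phi_{ab}(\rho)$.
\begin{enumerate}
\item[$(i)$] We have $\|\Phi\|=O(M)$ and $\ip{\Phi,\bar L_0\Phi}=O(\ep M^2)$.
If $s_a=s_b=0$, then also $\ip{\Phi,L_0\Phi}=O(\ep M^2)$.
\item[$(ii)$] If $a=b=J_i$, then
\[
\frac{1-|\rho|^2}{1+|\rho|^2}\,\ip{\Phi,\bar L_0\Phi}
\le\Delta_i\|\Phi\|^2+O(\ep^{3/2}M^2).
\]
\end{enumerate}}

\begin{pf}
$(i)$ For $a=b$ both terms on the left of \eqref{E:rect} are non-negative. The
function $S(x,y):=\|\Psi_{aa}[x,y]\|^2$ is symmetric by Lemma \ref{S:rect}, and
\eqref{E:P} and \eqref{E:rect} give
\[
0\le-y\,\del_yS=2y\ip{\Psi,(P+\bar P)\Psi}\le4(h_a+\bar h_a)S.
\]
Hence $S(x,y)=O(M^2)$. Using Lemma \ref{S:rect} first for $a=b$, and then
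together with the Cauchy--Schwarz inequality, we obtain for all $a,b$
\[
\|\Psi_{ab}[x,y]\|=O(M),\qquad
\ip{\Psi_{ab}[x,y],\bar P\Psi_{ab}[x,y]}=O(\ep M^2).
\]

Take $x^2+y^2=1$. Then $\kappa(\pm x+\im y)=\mp\im r$ with
$y=(1-r^2)/(1+r^2)$, and $r$ ranges over $(0,1)$. By \eqref{E:mix} the same two
bounds hold for $\Phi_{ab}(-\im r)$. The unitary
$\sigma:=(-1)^{L_0-\bar L_0}$ maps this state to $\pm\Phi_{ba}(-\im r)$, and
$\bar P+\sigma\bar P\sigma=2\bar L_0$. This proves the bound for $\bar L_0$
when $\rho=-\im r$. Other values of $\rho$ follow by rotation, using
\eqref{E:scale}. If $s_a=s_b=0$, then $h_a,h_b=O(\ep)$ and the same argument
applies to $P$.

$(ii)$ Let $\rho=-\im r$. Then $\sigma\Phi=\Phi$, so
$\ip{\Phi,\bar P\Phi}=\ip{\Phi,\bar L_0\Phi}$. By \eqref{E:mix},
$\Psi_{aa}[x,y]=\beta\Phi+\Theta$, where $|\beta|$ is bounded above and below,
$\|\Theta\|=O(\ep^{1/2}M)$ and $\ip{\Theta,\bar P\Theta}=O(\ep^2M^2)$. Insert
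this into the inequality $y\ip{\Psi,\bar P\Psi}\le\Delta_i\|\Psi\|^2$, which
follows from \eqref{E:rect}.
\end{pf}

\subsection{The Holomorphic Limit}\label{S:hol}

We prove that normalized four-point functions become holomorphic.

Let $\Pi_{m,\Lambda}$ be the projection onto the states of spin $m$ with
$\bar h\le\Lambda\ep$. For large $n$ it vanishes if $m<0$. Define
\[
[ab]_m:=\lim_{\Lambda\to\infty}\ \lim_n\
M^{-1}\,\Pi_{m,\Lambda}\Phi_{ab}(\tfrac12).
\]
These vectors are orthogonal for different $m$. By Proposition \ref{S:twist},
the part of $\Phi_{ab}(\rho)$ with $\bar h>\Lambda\ep$ has norm
$O(M\Lambda^{-1/2})$. The parts of large spin are uniformly small, by
\eqref{E:scale} and the bound at a larger value of $|\rho|$. On the range of
$\Pi_{m,\Lambda}$, passing from $\frac12$ to $\rho$ multiplies the state by
$(2\rho)^{m-s_a-s_b}|2\rho|^{O(\ep)}$. Therefore
\begin{equation}\label{E:series}
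\lim_nM^{-1}\Phi_{ab}(\rho)=\sum_{m\ge0}(2\rho)^{m-s_a-s_b}\,[ab]_m.
\end{equation}

\head{Proposition}{\it
The limit $W:=\lim M^{-2}\ip{a_1(z_1)\cdots a_4(z_4)}$ exists and is
holomorphic in four distinct points. It is M\"obius covariant with factors
$g'(z_k)^{s_k}$, where $s_k$ is the spin of $a_k$. For $0<|\rho|<1$,
\begin{equation}\label{E:W}
W(\rho,-\rho,-\rho^{-1},\rho^{-1})
=(-\rho^2)^{s_3+s_4}\sum_{m\ge0}
(2\rho)^{m-s_1-s_2}(-2\rho)^{m-s_3-s_4}\,\ip{[a_3a_4]_m,[a_1a_2]_m}.
\end{equation}}

\begin{pf}
Differentiate \eqref{E:four}. Each field $J$ inserted at a point $\zeta$ in the
first argument contributes the factor $-\bar\zeta^{-2}$, up to terms
$O(\ep^{1/2})e$ and factors tending to $1$. Apply this to
$\ip{\Phi_{a_3a_4}(-\bar\rho),\Phi_{a_1a_2}(\rho)}$. It shows that all
four-point functions at the displayed configuration are $O(M^2)$, and
\eqref{E:series} gives \eqref{E:W}.

The cross-ratio $\chi:=z_{12}z_{34}/(z_{13}z_{24})$ of this configuration is
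$4\rho^2/(1+\rho^2)^2$. It takes every non-zero value outside $[1,\infty)$.
After a permutation, any configuration is therefore mapped to a displayed one
by a M\"obius transformation, which can be chosen locally holomorphic in the
points. The remaining claims follow from \eqref{E:mix}.
\end{pf}

\subsection{The First Coefficients}\label{S:coeff}

We compute the coefficients of small spin.

Let $\cL$ be the closure of the union, over $\Lambda$, of the ultraproducts of
the spaces $\{D\le\Lambda\ep\}$. The operators $D/\ep$ define a non-negative
self-adjoint operator $H$ on $\cL$. Put
\[
u_{ij}:=[e_ie_j]_0\in\cL,\qquad \om_{ij}:=[J_ie_j]_1,\qquad
Q_{ij}:=[J_iJ_j]_2.
\]
By \eqref{E:three}, $u_{ij}=u_{ji}$, and these vectors have real inner
products.

\head{Proposition}{\it
\begin{enumerate}
\item[$(i)$] We have $[e_ie_j]_m=0$ for $m\ge1$.
\item[$(ii)$] The vector $u_{ij}$ lies in the domain of $H$, and
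$[J_iJ_j]_0=-\ga_{ij}$, where $\ga_{ij}:=\frac12(\la_i+\la_j-H)u_{ij}$.
\item[$(iii)$] We have $[J_iJ_j]_1=0$.
\item[$(iv)$] We have
$\ip{\om_{ij}+\om_{ji},\om_{kl}+\om_{lk}}=\ip{u_{ij},Hu_{kl}}$.
\end{enumerate}}

\begin{pf}
$(i)$ This is the bound for $L_0$ in Proposition \ref{S:twist}.

$(ii)$ Let $e_p$ be any light basis vector and $\alpha:=h_p-h_i-h_j$. By
\eqref{E:three},
\[
\ip{e_p,\Phi_{J_iJ_j}(\tfrac12)}
=\ep^{-1}\alpha(1-\alpha)\,\ip{e_p,\Phi_{ij}(\tfrac12)}.
\]
This proves the formula on each space $\{D\le\Lambda\ep\}$. Now let
$\Lambda\to\infty$.

$(iii)$ Fix $\bar h\le\Lambda\ep$ and put $\alpha:=\bar h-h_i-h_j=O(\ep)$. The
component of $\Phi_{ij}$ of weight $(\bar h,\bar h)$ is $|z-w|^{2\alpha}v$ for
a light state $v$. By \eqref{E:ward} for $m=-1,0$, the component of weight
$(1+\bar h,\bar h)$ has the form
\[
|z-w|^{2\alpha}(zp+wq),\qquad p+q=L_{-1}v.
\]
In what follows, norms are summed in squares over $\bar h$. We have
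$\|p+q\|=O(\ep^{1/2}M)$, and $\|p-q\|=o(M)$ by $(i)$. Applying $\del_z\del_w$
produces a factor $O(\alpha)$, because $zp+wq$ is linear. Hence
$\Pi_{1,\Lambda}\Phi_{J_iJ_j}(\frac12)=o(M)$.

$(iv)$ By \eqref{E:ward},
\[
\Phi_{J_ie_j}(\tfrac12)+\Phi_{J_je_i}(-\tfrac12)
=\ep^{-1/2}L_{-1}\Phi_{ij}(\tfrac12).
\]
Apply $\Pi_{1,\Lambda}$ and divide by $M$. The left side converges to
$\om_{ij}+\om_{ji}$. On the right side use
$\Pi_{1,\Lambda}L_{-1}=L_{-1}\Pi_{0,\Lambda}$ and the identity
$\ip{L_{-1}v,L_{-1}v'}=\ip{v,Dv'}$ for light states.
\end{pf}

\subsection{Wick's Formula}\label{S:wick}

We determine the limit four-point functions and compare their expansions.

\head{Proposition}{\it
\begin{enumerate}
\item[$(i)$] The number $\ip{u_{ij},u_{kl}}$ is symmetric in all four indices.
\item[$(ii)$] We have $\ip{\om_{kl},\om_{ij}}=\ip{\ga_{ik},u_{jl}}$.
\item[$(iii)$] We have
\[
\ip{u_{ij},Hu_{kl}}+\ip{u_{ik},Hu_{jl}}+\ip{u_{il},Hu_{jk}}
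=(\la_i+\la_j+\la_k+\la_l)\ip{u_{ij},u_{kl}}.
\]
\item[$(iv)$] We have
$\ip{Q_{kl},Q_{ij}}=\ip{\ga_{ik},\ga_{jl}}+\ip{\ga_{il},\ga_{jk}}$.
\item[$(v)$] At least one of the vectors $u_{ii}$ is non-zero.
\end{enumerate}}

\begin{pf}
$(i)$ For the fields $e_i,e_j,e_k,e_l$, only $m=0$ contributes to \eqref{E:W}.
So $W$ is the constant $\ip{u_{ij},u_{kl}}$, and $W$ is symmetric.

$(ii)$ For the fields $J_i,J_k,e_j,e_l$, again only $m=0$ contributes. By
covariance and analytic continuation, $W=-z_{12}^{-2}\ip{u_{jl},\ga_{ik}}$
everywhere. Now apply \eqref{E:W} to the ordering $J_i,e_j,J_k,e_l$. It gives
\[
\sum_{m\ge0}(-4\rho^2)^{m-1}\ip{[J_ke_l]_m,[J_ie_j]_m}
=\frac{\ip{u_{jl},\ga_{ik}}}{(1+\rho^2)^2}.
\]
Compare the constant terms.

$(iii)$ Expand the left side of Proposition \ref{S:coeff}\,$(iv)$ by $(ii)$,
insert the definition of $\ga$, and use $(i)$.

$(iv)$ For the fields $J_i,J_j,J_k,J_l$, equation \eqref{E:W} and Proposition
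\ref{S:coeff} give
\begin{equation}\label{E:JJJJ}
z_{12}^2z_{34}^2\,W=\ip{\ga_{ij},\ga_{kl}}+\chi^2\ip{Q_{kl},Q_{ij}}+O(\chi^3)
\end{equation}
as $\chi\to0$. Put
\[
W_0:=\frac{\ip{\ga_{ij},\ga_{kl}}}{z_{12}^2z_{34}^2}
+\frac{\ip{\ga_{ik},\ga_{jl}}}{z_{13}^2z_{24}^2}
+\frac{\ip{\ga_{il},\ga_{jk}}}{z_{14}^2z_{23}^2}.
\]
By \eqref{E:JJJJ}, $W-W_0$ is regular at $z_1=z_2$. By symmetry it is regular
at $z_1=z_3$ and at $z_1=z_4$. By covariance it vanishes as $z_1\to\infty$.
Liouville's theorem gives $W=W_0$. The claim follows from the coefficient of
$\chi^2$ in \eqref{E:JJJJ}.

$(v)$ If all $u_{ii}$ vanish, then so do all $\ga_{ii}$. Hence $W=0$ for four
equal fields. But by the definition of $M$ and \eqref{E:half}, one such $W$
takes the value $1$.
\end{pf}

\subsection{Proof of the Tower Theorem}\label{S:towerproof}

We derive Theorem \ref{S:towers} from the moments of one spectral measure.

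Suppose that the theorem fails. Then there is a sequence of theories with a
basis vector $e_i$ of dimension $\ep\to0$ and with no dimension in
$[\frac54\ep,5\ep]$. Apply the preceding sections to the fields $e_i$ and
$J_i$, so that $\la_i=1$. Put $u:=u_{ii}$ and $\ga:=\frac12(2-H)u$. The
spectral measure $\nu$ of $H$ in $u$ is non-zero and is supported in
$[0,\frac54]\cup[5,\infty)$. Proposition \ref{S:wick}\,$(iii)$ gives
\begin{equation}\label{E:mean}
\int(3x-4)\,d\nu=0.
\end{equation}

Divide the inequality of Proposition \ref{S:twist}\,$(ii)$ by $\ep M^2$, keep
only the range of $\Pi_{0,\Lambda}$ on its left side, and pass to the limit
using \eqref{E:series}. Let $\Lambda\to\infty$, multiply by $|2\rho|^4$, and
let $\rho\to0$. We obtain $\frac12\|H^{1/2}\ga\|^2\le\|\ga\|^2$, that is,
$\int(2-x)^3\,d\nu\ge0$. Adding twice \eqref{E:mean} yields
\[
\int x(x^2-6x+6)\,d\nu\le0.
\]
The integrand is positive on $(0,\frac54]\cup[5,\infty)$. So $\nu$ is
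concentrated at $0$, which contradicts \eqref{E:mean}. \hfill$\Box$

\section{The Algebra of Light Fields}\label{C:algebra}

\head{Summary}
In section \ref{S:comm} we represent the limit by functions. In sections
\ref{S:convex} and \ref{S:dirichlet} we show that $H$ is a diffusion operator
that satisfies the Bakry--\'Emery inequality. In section \ref{S:dim} we bound
the dimension.

\head{Conventions}
From now on the sequence converges and its central charges are at most $c$. All
chosen indices lie in $I$. We identify $\cL$ with $\ell^2(I)$, so that
$He_i=\la_ie_i$, and we work with its real part. We put $P_t:=e^{-tH}$ and
denote by $\cV$ the linear span of the $e_i$. The domain $\cW$ of $H^{1/2}$
carries its graph norm, and $\cE(f,g):=\ip{H^{1/2}f,H^{1/2}g}$. We abbreviate
$\cE(f,f)$ by $\cE(f)$, and likewise for other bilinear maps.

\subsection{The Commutative Algebra}\label{S:comm}

We remove the normalization $M$ and apply the spectral theorem.

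\head{Proposition}{\it
For every finite set of indices the numbers $M$ have a finite positive limit.
There are a compact space $\hat X$, a probability measure $m$ on it, and an
identification $\cL=L^2(\hat X,m)$ such that $e_0=1$, $\|e_i\|_\infty=\|M_i\|$
and $C_{ijk}=\int e_ie_je_k\,dm$.}

\begin{pf}
For fixed $\Lambda$, the state $\Pi_{0,\Lambda}\Phi_{ii}(\frac12)$ is a sum of
boundedly many terms $C_{iik}e_k$, with convergent coefficients. If
$M\to\infty$, then all $u_{ii}$ vanish, contrary to Proposition
\ref{S:wick}\,$(v)$. Since $C_{ii0}=1$, the numbers $M$ are also bounded below.

The identities of section \ref{C:four} are homogeneous, so from now on we omit
the division by $M$. Then $u_{ij}=M_ie_j$. By Proposition \ref{S:wick}\,$(i)$
the bounded symmetric operators $M_i$ commute. The vector $e_0$ is cyclic,
because $M_ie_0=e_i$. Take for $\hat X$ the joint spectrum of the $M_i$ and for
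$m$ the spectral measure of $e_0$.
\end{pf}

Thus $u_{ij}=e_ie_j$. For $f,g\in\cV$ the product $fg$ lies in the domain of
$H$, and we define
\[
\Gamma(f,g):=\tfrac12\big(fHg+gHf-H(fg)\big)\in L^2.
\]
Then $\Gamma(e_i,e_j)=\ga_{ij}$ and $\int\Gamma(f,g)\,dm=\cE(f,g)$.

\subsection{Convexity}\label{S:convex}

We apply reflection positivity to the field $\del\bar\del f$ at distance
$e^{-s/\ep}$ from its mirror image.

\head{Proposition}{\it
For $f,h\in\cV$ the function
\[
K(s):=\int h^2\,P_s\big((P_{-s}f)^2\big)\,dm
\]
is convex on $[0,\infty)$, and $K'(s)=2\int h^2P_s\Gamma(P_{-s}f)\,dm$.}

\begin{pf}
The formula for $K'$ follows from the definition of $\Gamma$. Write
$f=\sum a_ie_i$ and $h=\sum b_je_j$. Fix $s>0$ and put $2r:=e^{-s/\ep}$. Let
$\Xi_{ik}(r)$ be the value of $\del_z\del_{\bar z}\del_w\del_{\bar w}\Phi_{ik}$
at $(\im r,-\im r)$. By \eqref{E:half} and \eqref{E:four},
\begin{equation}\label{E:pos}
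\sum_{i,j,k,l}a_ia_kb_jb_l\,\ip{\Phi_{jl}(\tfrac\im2),\Xi_{ik}(r)}
=\Big\|\sum_{i,j}4^{\Delta_j}a_ib_j\,
\del_z\del_{\bar z}\Psi_{ij}(\im r,2\im)\Big\|^2\ge0.
\end{equation}
We multiply by $\ep^{-2}(2r)^4$ and compute the limit of each term.

By \eqref{E:ward} for $m=-1,0$, the state $\Xi_{ik}(\frac12)$ is obtained from
$\Phi_{ik}(\frac\im2)$ by a polynomial in $L_0,L_{-1},\bar L_0,\bar L_{-1}$
with bounded coefficients. We have $\|L_{-1}v\|\le\|(1+D)v\|$, and the same for
$\bar L_{-1}$. By \eqref{E:scale} and the bound for $\Phi_{ik}(\frac{3\im}4)$,
it follows that $\|\Xi_{ik}(\frac12)\|=O(1)$. Moreover,
\[
(2r)^4\,\Xi_{ik}(r)=(2r)^{D-\Delta_i-\Delta_k}\,\Xi_{ik}(\tfrac12).
\]
So the states with $D\ge1$ contribute $O(\ep^{-2}e^{-s/\ep})$, which tends to
zero.

By \eqref{E:three}, a light basis vector $e_p$ contributes
\[
\ep^{-2}\alpha^2(1-\alpha)^2\,e^{-2s\alpha/\ep}\,C_{ikp}C_{jlp},
\qquad \alpha:=h_p-h_i-h_k.
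\]
The sums $\sum_pC_{ikp}^2$ and $\sum_pC_{jlp}^2$ are bounded, and the factor in
front is uniformly small when $\Delta_p/\ep$ is large. Hence we may pass to the
limit term by term. The rescaled left side of \eqref{E:pos} tends to
\[
\tfrac14\sum_{i,k,p}a_ia_k\,(\la_p-\la_i-\la_k)^2\,
e^{-s(\la_p-\la_i-\la_k)}\,C_{ikp}\,\ip{e_p,h^2}=\tfrac14K''(s).
\]
Thus $K''(s)\ge0$.
\end{pf}

\subsection{The Dirichlet Form}\label{S:dirichlet}

We show that $P_t$ is a diffusion semigroup of non-negative curvature.

\head{Proposition}{\it
The form $\cE$ is a strongly local Dirichlet form. The map $\Gamma$ extends to
its carr\'e du champ $\cW\times\cW\to L^1$, and $\Gamma(f)$ is bounded for
$f\in\cV$. For $t>0$ we have, almost everywhere,
\begin{align}
\Gamma(P_tf)&\le P_t\Gamma(f)&&(f\in\cW),\label{E:BE}\\
2t\,\Gamma(P_tf)&\le P_t(f^2)&&(f\in L^2).\label{E:reverse}
\end{align}}

\begin{pf}
{\it Boundedness.} Let $f,h\in\cV$. By Proposition \ref{S:wick}\,$(ii)$, the
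number $\int h^2\Gamma(f)\,dm$ is the squared norm of a linear combination of
the $\om_{ij}$, so it is non-negative. Take $s:=T/2$ with $T$ from Definition
\ref{S:limits}. Convexity and $K(0)\ge0$ give
\[
2s\int h^2\Gamma(f)\,dm=sK'(0)\le K(s)
\le\big\|P_s((P_{-s}f)^2)\big\|_\infty\|h\|_2^2.
\]
The supremum norm is finite, because
$\|P_sg\|_\infty^2\le\|g\|_2^2\sum e^{-T\la_i}\|M_i\|^2$. A non-negative form
that is bounded on the diagonal is bounded. Hence
$\|h\Gamma(f)\|_2\le C\|h\|_2$ for $h\in\cV$, and by Fatou's lemma for all
$h\in L^2$. Thus $\Gamma(f)$ is bounded, and therefore non-negative.

It follows that $|\Gamma(f,g)|^2\le\Gamma(f)\Gamma(g)$. So $\Gamma$ extends
continuously to $\cW\times\cW\to L^1$, and for $g\in\cV$ the map
$\Gamma(g,\cdot):\cW\to L^2$ is continuous.

{\it The Leibniz rule.} Let $g\in\cV$. The identity
$H(gh)=gHh+hHg-2\Gamma(g,h)$ extends from $h\in\cV$ to all $h$ in the domain of
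$H$, because $\cV$ is a core. By Propositions \ref{S:coeff}\,$(iv)$ and
\ref{S:wick}\,$(ii)$, for $h\in\cV$ we have
\[
\cE(gh)=\int\big(g^2\Gamma(h)+2gh\,\Gamma(g,h)+h^2\Gamma(g)\big)\,dm.
\]
So multiplication by $g$ is bounded on $\cW$. With
$\tau:=\int e_ie_je_ke_l\,dm$ we compute
\begin{align*}
2\int e_l\,\Gamma(e_i,e_je_k)\,dm
&=\ip{u_{il},Hu_{jk}}+(\la_i-\la_l)\tau,\\
2\int e_l\,(e_j\ga_{ik}+e_k\ga_{ij})\,dm
&=(2\la_i+\la_j+\la_k)\tau-\ip{u_{jl},Hu_{ik}}-\ip{u_{kl},Hu_{ij}}.
\end{align*}
The right sides agree by Proposition \ref{S:wick}\,$(iii)$. By linearity and
continuity,
\[
\Gamma(v,gh)=g\,\Gamma(v,h)+h\,\Gamma(v,g)\qquad(g\in\cV,\ v,h\in\cW).
\]

{\it The chain rule.} By induction,
$\Gamma(v,\varphi(f))=\varphi'(f)\Gam(v,f)$ for $f\in\cV$ and polynomials
$\varphi$. Since $f$ is bounded, this extends to $\varphi\in C^1$. Let
$\varphi'$ be bounded, and let $f_r\in\cV$ converge to $f$ in $\cW$ and almost
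everywhere. Then $\varphi(f_r)$ is a Cauchy sequence in $\cW$, so the rule
holds for all $f\in\cW$. In particular,
$\cE(\varphi(f))\le\|\varphi'\|_\infty^2\,\cE(f)$. Hence $\cE$ is a Dirichlet
form and $P_t$ is Markovian.

Polarizing the chain rule for squares gives the Leibniz rule for all bounded
functions in $\cW$. So $\Gamma$ is the carr\'e du champ. Given $a\in\mathbb R$,
choose $\varphi_r\to0$ uniformly with $|\varphi_r'|\le1$ and
$\varphi_r'\to1_{\{a\}}$ pointwise. Then $\varphi_r(f)\to0$ weakly in $\cW$,
and therefore
\[
\int_{\{f=a\}}\Gamma(f)\,dm=\lim\cE(f,\varphi_r(f))=0.
\]
Thus $\cE(f,g)=0$ whenever $(f-a)g=0$, which is strong locality.

{\it The inequalities.} Let $f,h\in\cV$, and apply Proposition \ref{S:convex}
to $P_tf$ and $h$. The inequalities $K'(0)\le K'(t)$ and $tK'(0)\le K(t)$ are
\eqref{E:BE} and \eqref{E:reverse} integrated against $h^2$. All functions that
occur are bounded, so both inequalities hold almost everywhere. They extend to
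the stated $f$ by continuity.
\end{pf}

\subsection{The Dimension}\label{S:dim}

We compare the states $Q_{ij}$ with the descendants $L_{-2}e_k$.

\head{Proposition}{\it
For $f_1,\dots,f_r\in\cW$, the matrix $(\Gamma(f_i,f_j))$ has rank at most $c$
almost everywhere.}

\begin{pf}
For a formal sum $S=\sum_\alpha h_\alpha\,df_\alpha\,dg_\alpha$ define
$\tr S:=\sum h_\alpha\Gamma(f_\alpha,g_\alpha)$ and
\[
|S|^2:=\tfrac12\sum_{\alpha,\beta}h_\alpha h_\beta\big(
\Gamma(f_\alpha,f_\beta)\Gamma(g_\alpha,g_\beta)
+\Gamma(f_\alpha,g_\beta)\Gamma(g_\alpha,f_\beta)\big).
\]
These are the pointwise trace and squared norm of a symmetric tensor for the
semidefinite form $\Gamma$. We claim that
\begin{equation}\label{E:sug}
\int(\tr S)^2\,dm\le c\int|S|^2\,dm.
\end{equation}

First let $S=\sum q_{ij}\,de_i\,de_j$ with real constants $q_{ij}$, and put
$Q:=\sum q_{ij}Q_{ij}$. Proposition \ref{S:wick}\,$(iv)$ says that
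$\|Q\|^2=2\int|S|^2dm$. With $\alpha:=h_k-h_i-h_j$, equations \eqref{E:ward}
and \eqref{E:three} give
\[
\ip{L_{-2}e_k,\Phi_{J_iJ_j}}
=\ep^{-1}C_{ijk}\,\del_z\del_w\Big(\big(\alpha(z^2+zw+w^2)
+3h_iz^2+3h_jw^2\big)|z-w|^{2\alpha}\Big).
\]
A derivative of $|z-w|^{2\alpha}$ costs a further factor $O(\ep)$. So this
expression has the same limit as $\ep^{-1}\alpha C_{ijk}$, namely
$-\ip{e_k,\ga_{ij}}$. The state $L_{-2}e_k$ has spin two. Hence
$\ip{L_{-2}h,Q}=-\int h\tr S\,dm$ for $h\in\cV$. The Virasoro relations give
$\|L_{-2}h\|^2\le\frac c2\|h\|_2^2$ in the limit. Now \eqref{E:sug} follows
from the Cauchy--Schwarz inequality.

Let $\mathcal A$ be the algebra of bounded $f\in\cW$ with $\Gamma(f)$ bounded.
Both $|\tr(df\,dg)|$ and $|df\,dg|$ are at most
$(\Gamma(f)\Gamma(g))^{1/2}$. We may therefore approximate in $\cW$, first the
$f_\alpha$ and then the $g_\alpha$. This proves \eqref{E:sug} for constant
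$h_\alpha$ and $f_\alpha,g_\alpha\in\mathcal A$. The identity
\[
2h\,df\,dg=df\,d(hg)+dg\,d(hf)-d(fg)\,dh
\]
extends it to $h_\alpha\in\mathcal A$, and density extends it to
$h_\alpha\in L^2$.

Suppose that the matrix $(\ga_{ij})$ of some $N$ basis functions is invertible
on a set $E$ of positive measure. After shrinking $E$, its inverse $(\ga^{ij})$
is bounded there. For $S:=1_E\sum\ga^{ij}de_i\,de_j$ we have
$\tr S=|S|^2=N\,1_E$. So \eqref{E:sug} gives $N\le c$. This proves the
proposition for functions in $\cV$. A bound on the rank survives limits almost
everywhere, and $\cV$ is dense in $\cW$.
\end{pf}

\section{The Target Space}\label{C:space}

\head{Summary}
A Dirichlet form that satisfies \eqref{E:BE} need not come from a metric space.
On Wiener space, for instance, almost any two points are at infinite distance.
In section \ref{S:max} we derive two maximal inequalities from the dimension
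bound. In section \ref{S:metric} we use them to construct $X$, and in section
\ref{S:rcd} we complete the proof of Theorem \ref{S:limits}.

\head{Conventions}
We keep the conventions of section \ref{C:algebra}. If $I=\{0\}$ we take for
$X$ a point, so we assume $\la_1<\infty$.

\subsection{Maximal Inequalities}\label{S:max}

We bound the Fisher information of the heat kernel and draw two consequences.

\head{Lemma}{\it
Let $A_1,\dots,A_r$ be a measurable partition of $\hat X$ and put
$v_i:=P_t1_{A_i}$. With the convention $0/0=0$, we have almost everywhere
\[
\sum_i\frac{\Gamma(v_i)}{v_i}\le\frac c{2t}.
\]}

\begin{pf}
Apply \eqref{E:reverse} to $\sum\xi_i1_{A_i}$ for all rational $\xi$. At almost
every point we get $2t\sum\xi_i\xi_j\Gamma(v_i,v_j)\le\sum\xi_i^2v_i$ for all
$\xi$. So $\Gamma(v_i)=0$ where $v_i=0$. Over the remaining indices, the matrix
$\Gamma(v_i,v_j)/\sqrt{v_iv_j}$ has eigenvalues at most $1/(2t)$. Its rank is
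at most $c$ by Proposition \ref{S:dim}. The sum is its trace.
\end{pf}

\head{Proposition}{\it
Let $t,\Lambda>0$ and put
$K_\Lambda:=\sum_{\la_i\le\Lambda}\|e_i\|_\infty^2$.
\begin{enumerate}
\item[$(i)$] If $f_j\in\cW$ is a sequence with $\Gamma(f_j)\le1$, then
\[
\int\sup_j|f_j-P_tf_j|\,dm\le\sqrt{2ct}.
\]
\item[$(ii)$] If $g_j$ is a sequence of functions with $|g_j|\le2$, then
\[
\int\sup_jP_t|g_j|\,dm\le2K_\Lambda\sup_j\|g_j\|_1+\frac c{2t\Lambda}.
\]
\end{enumerate}}

\begin{pf}
By monotone convergence we may assume that both families are finite.

$(i)$ Enlarge the family by the functions $-f_j$. Choose a partition such that
the supremum equals $f_j-P_tf_j$ on $A_j$. The integral is then
\[
\int_0^t\sum_j\cE(P_s1_{A_j},f_j)\,ds
\le\int_0^t\!\int\sum_j\Gamma(P_s1_{A_j})^{1/2}\,dm\,ds.
\]
Since $\sum_jP_s1_{A_j}=1$, the Lemma and the Cauchy--Schwarz inequality bound
the inner sum by $(c/2s)^{1/2}$.

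$(ii)$ Choose a partition such that the supremum equals $P_t|g_j|$ on $A_j$,
and put $w_j:=(P_t1_{A_j})^{1/2}$. The integral equals
$\sum_j\int|g_j|w_j^2\,dm$, and $\sum\|w_j\|_2^2=1$. Apply the chain rule to
$(P_t1_{A_j}+\theta)^{1/2}$ and let $\theta\to0$. Together with the Lemma this
gives $\sum\cE(w_j)\le c/(8t)$. Split $w_j=w_j'+w_j''$ into its spectral parts
with $H\le\Lambda$ and $H>\Lambda$. Then
\[
\|w_j'\|_\infty^2\le K_\Lambda\|w_j\|_2^2,\qquad
\|w_j''\|_2^2\le\cE(w_j)/\Lambda.
\]
The claim follows from $w_j^2\le2(w_j')^2+2(w_j'')^2$.
\end{pf}

\subsection{The Metric}\label{S:metric}

We realize the Dirichlet space on a complete separable metric space.

\head{Proposition}{\it
The probability space $(\hat X,m)$ is isomorphic, modulo null sets, to a Polish
space $X$ with a measure of full support, such that the following holds. Every
$f\in\cW$ with $\Gamma(f)\le1$ has a continuous representative. The intrinsic
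distance
\[
d(x,y):=\sup\{|f(x)-f(y)|\mid f\in\cW,\ \Gamma(f)\le1\}
\]
is finite and complete, and it induces the topology of $X$.}

\begin{pf}
Let $B$ be the set of $f\in\cW$ with $|f|\le1$ and $\Gamma(f)\le1$. It is
precompact in $L^2$, because $H$ has compact resolvent. Choose a sequence
$(f_j)$ in $B$ that is dense for the $L^2$ norm, and consider the map
$F:=(f_j)_j:\hat X\to\ell^\infty$.

{\it Separability.} Given $\theta>0$, choose $l(j)$ in a finite set of indices
such that $g_j:=f_j-f_{l(j)}$ satisfies $\|g_j\|_1\le\theta$ for all $j$. We
have
\[
\sup_j|g_j|\le2\sup_j|f_j-P_tf_j|+\sup_jP_t|g_j|.
\]
By Proposition \ref{S:max}, the integral of the left side is at most
\[
2\sqrt{2ct}+\frac c{2t\Lambda}+2K_\Lambda\theta.
\]
This is as small as we like if we choose first $t$, then $\Lambda$, then
$\theta$. The map $(f_{l(j)})_j$ takes values in a finite-dimensional subspace
of $\ell^\infty$. So $F$ is almost everywhere a norm limit of such maps, and it
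agrees almost everywhere with a Borel map into a separable closed subspace.

Let $X$ be the support of $F_*m$, with the distance $d_1\le2$ induced from
$\ell^\infty$. It is complete and separable. Each $e_i$ is a multiple of an
element of $B$, so the $f_j$ generate all measurable sets modulo null sets.
Hence $F$ is an isomorphism of measure spaces. We write $m$ for $F_*m$.

{\it Continuous representatives.} The $f_j$ are coordinates on $X$, so they are
$1$-Lipschitz for $d_1$. Every element of $B$ is almost everywhere the limit of
a sequence of them, and hence has a $1$-Lipschitz representative. Now let
$\Gamma(f)\le1$. The truncations $\max(-1,\min(f-a,1))$ for rational $a$ lie in
$B$. Therefore
\[
\min(|f(x)-f(y)|,2)\le d_1(x,y)
\]
for $x,y$ in a set of full measure. This set is dense, so $f$ has a continuous
representative, and the inequality holds everywhere. Since the coordinates are
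admissible in the definition of $d$, we get $\min(d,2)=d_1$. Thus $d$ is
complete and induces the same topology.

{\it Finiteness.} Let $U_x$ be the ball of radius $1$ around $x$. It has
positive measure. If $\Gamma(f)\le1$, then $\|f-\int f\,dm\|_2^2\le1/\la_1$.
Averaging over $U_x$ gives
\[
\Big|f(x)-\int f\,dm\Big|\le1+\big(\la_1m(U_x)\big)^{-1/2}.
\]
So $d$ is finite.
\end{pf}

\subsection{Proof of the Main Theorem}\label{S:rcd}

We use the following result of Ambrosio, Gigli and Savar\'e
\cite[Theorems 3.14 and 4.17]{AGS}, which we state for probability measures.

\head{Theorem}{\it
Let $m$ be a probability measure of full support on a Polish space $X$. Let
$\cE$ be a strongly local Dirichlet form on $L^2(X,m)$ with a carr\'e du champ
$\Gamma$, whose domain contains the constants. Assume that \eqref{E:BE} holds
and that the conclusions of Proposition \ref{S:metric} on continuous
representatives and on $d$ hold. Assume also that $\cE$ is upper regular: for
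every $f$ in a dense subset of its domain there are bounded continuous
functions $f_r\to f$ in $L^2$ and bounded upper semicontinuous functions $g_r$
with $\Gamma(f_r)^{1/2}\le g_r$ and $\limsup\int g_r^2\,dm\le\cE(f)$.

Then $\cE$ is twice the Cheeger energy of $(X,d,m)$, and $(X,d,m)$ satisfies
$\RCD(0,\infty)$.}

\medskip
By Propositions \ref{S:dirichlet} and \ref{S:metric}, only upper regularity
remains to be checked. Let $f\in\cV$, and put $f_r:=P_{1/r}f$ and
$g_r:=(P_{1/r}\Gamma(f))^{1/2}$. The functions $f$ and $\Gamma(f)$ are bounded.
So by \eqref{E:reverse} and Proposition \ref{S:metric}, $f_r$ and $g_r$ are
bounded and continuous. By \eqref{E:BE} we have $\Gamma(f_r)\le g_r^2$, and
$\int g_r^2\,dm=\cE(f)$.

Hence $X$ satisfies $\RCD(0,\infty)$, its Laplacian is $-H$, and
$\Gamma(f,g)=\nabla f\cdot\nabla g$. The $e_i$ are bounded, and they are
Lipschitz because $\Gamma(e_i)$ is bounded. Part $(i)$ of Theorem
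\ref{S:limits} now follows from Proposition \ref{S:comm}, and part $(iii)$ from
Proposition \ref{S:dim}. \hfill$\Box$

\appendix
\section{Bibliographical Notes}\label{A:notes}

\head{Section 1}
OPE-algebras and their toroidal examples are due to Kapustin and Orlov
\cite{KO}, and Rosellen \cite{R} developed their general theory. Full vertex
operator algebras are due to Moriwaki \cite{M}; for unitarity see \cite{AMT}.
Convergence of the operator product in the whole disc is discussed in
\cite{PRER}. In the special case $c=1$, the compact unitary theories have been
classified by Eberhardt and Levine \cite{EL}.

The expectations $(a)$--$(d)$ are from Kontsevich and Soibelman
\cite[section 2]{KS}. The idea of recovering a geometry from a conformal field
theory goes back to Fr\"ohlich and Gaw\c{e}dzki \cite{FG}, who treat WZW
models. Roggenkamp and Wendland \cite{RW} define limits of sequences of
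theories and determine the limit of the minimal models. Definition
\ref{S:limits} keeps only the light part of their data and adds condition
$(iii)$. Acharya and Douglas \cite{AD} discuss the analogy with Gromov's
theorem and the connection with towers of light states.

\head{Section 2}
Differentiating the crossing equation at a symmetric point is a standard way to
find the mean weight of an operator product; see \cite{KKO}. The identity
\eqref{E:rect} is a form of this idea that applies to derivatives of fields.

The closest earlier work is that of Ooguri and Wang \cite{OW}. They study limits
along a conformal manifold in which a dimension tends to zero. They identify
the normalized derivatives of light fields as currents, bound their number by
$c$, and find a tower of light fields. The use of the fields $J_i$ is theirs.
The uniform estimates and the formulas with variable coefficients $\ga_{ij}$
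are what we need to pass from such currents to a curved space.

The moment argument of section \ref{S:towerproof} follows Bonifacio and
Hinterbichler \cite{BH}, who bound ratios of consecutive eigenvalues of
Einstein manifolds. Numerical bounds on the operator product of a light scalar
with itself go back to Rychkov and Vichi \cite{RV}.

\head{Section 3}
The idea that the Bakry--\'Emery inequality should follow from the unitarity of
a conformal field theory is due to Kontsevich; see Soibelman \cite{S} and
\cite{AD}. The function $K$, and the passage from its convexity to
\eqref{E:BE} and \eqref{E:reverse}, are standard in the Bakry--\'Emery
calculus \cite{BGL}. Inequality \eqref{E:sug} is a local version of the bound
on the central charge that comes from the Sugawara construction.

\head{Section 4}
Embedding a space by its heat kernel is an idea of B\'erard, Besson and Gallot
\cite{BBG}. The functions $w_j$ of section \ref{S:max} are a discrete variant
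of such an embedding. For the condition $\RCD(0,\infty)$ see \cite{AGS}.

\end{document}
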